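# Motorcycle Graphs and Straight Skeletons in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the motorcycle graph of $n$ motorcycles in general position can be computed deterministically in $n\cdot 2^{O(\sqrt{\log n\log\log n})}=n^{1+o(1)}$ time on a real RAM. The best previous bound was $O(n^{4/3+\varepsilon})$. We obtain the same almost-linear bound for the straight skeleton of a polygon with holes in general position. For motorcycles with $O(\log n)$-bit coordinates, the time drops to $n\log^{O(1)}n$.

## 1 Introduction

In the *motorcycle graph* problem, $n$ points start moving in the plane at time $0$, each with its own constant velocity. A point crashes when it reaches a location that another point has already visited, and the task is to find all the crashes. This problem is the bottleneck in computing straight skeletons. In this paper, we lower the exponent of its running time from $4/3$ to $1$. First, we review where the exponent $4/3$ comes from.

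### 1.1 Prior work: motorcycle graphs and ray shooting

Eppstein and Erickson [6] introduced the problem and solved it in $O(n^{17/11+\varepsilon})$ time. Cheng and Vigneron [5] improved this to $O(n^{3/2}\log n)$.

Vigneron and Yan [14] reached $O(n^{4/3+\varepsilon})$. They maintain non-crossing *tentative tracks*, which may run past the true crash points. A track is extended with a ray-shooting query. When two tracks conflict, both are shortened with a *halving query*, which finds an approximate median of the possible crossings along a track. In general, both queries rely on range searching and take $O(n^{1/3+\varepsilon})$ time.

Mamano et al. [10], in their study of nearest-neighbor chains, give the bound $O(P(n)+nT(n))$. Here $P$ and $T$ are the preprocessing and operation times of a dynamic ray-shooting structure in $\mathbb R^3$. With the structure of [1], this is again $O(n^{4/3+\varepsilon})$, and we know of no better general bound. Near-linear bounds were known in special cases, such as a constant number of directions, or motorcycles that start on the boundary of a simple polygon [10, 14].

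### 1.2 Our contributions

We improve the motorcycle graph theorems of [10, 14] as follows.

**Theorem 1.1.** *The motorcycle graph of $n$ motorcycles in general position can be computed deterministically in $n\cdot 2^{O(\sqrt{\log n\log\log n})}$ time on a real RAM.*

We keep the tentative tracks of Vigneron and Yan, and replace both of their queries.

**Soft ray shooting.** We let a ray-shooting query stop before it hits anything. Such queries take polylogarithmic amortized time, and only a few of the rays that stop early can be stored at once. The closest earlier result is by Ishaque, Speckmann, and Tóth [7], who shoot rays in polylogarithmic amortized time provided that every ray becomes a permanent obstacle. Like them, we pay for a ray by the convex hulls that it splits, but we must also support deletions. The terms *soft* and *hard* are borrowed from the soft nearest-neighbor structure of [10].

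**Nested time horizons.** Instead of halving tracks one at a time, we extend many tracks up to a common time and recurse on the few that do not get there. If this causes many conflicts, then many crashes must happen before that time. These crashes pay for a search for a better time.

**Consequences.** We obtain an $n^{1+o(1)}$-time algorithm for straight skeletons, and a simpler near-linear motorcycle graph algorithm for inputs of bounded precision.

**Paper organization.** Section 2 presents the data structure. Section 3 uses it as a black box to prove Theorem 1.1 and its consequences. Section 4 lists open questions.

## 2 The Soft Ray-Shooting Data Structure

In this section, segments are bounded and non-vertical, and each endpoint may be included or excluded.

**Definition 2.1 (Soft ray-shooting data structure).** Maintain a set of pairwise disjoint segments under insertions, deletions, and queries. A query is a segment $[p,q)$ that meets each stored segment in at most one point. The answer is a point $z$ of one of two types:

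- *Hard:* the first point of $[p,q)$ on a stored segment, together with that segment, or $z=q$ if there is none.
- *Soft:* a point strictly between $p$ and $q$ such that $[p,z)$ meets no stored segment.

In both cases the query inserts $[p,z)$, if it is nonempty. A segment inserted by a soft answer is called *soft*.

**Theorem 2.2.** *Given $N\ge K\ge 1$, there is a deterministic soft ray-shooting data structure that, starting from the empty set, performs any sequence of at most $N$ operations in $NK\log^{O(1)}N$ total time. At every moment, at most $N/K$ of its stored segments are soft.*

We use the following result.

**Lemma 2.3 ([9]).** *The outer common tangents of two disjoint convex polygons with at most $m$ vertices, stored in balanced trees, can be found in $O(\log m)$ time.*

### 2.1 Soft ray-shooting implementation

Following Bentley and Saxe [2], we keep the segments in $O(\log N)$ *buckets*. Insertions combine buckets as in a binary counter, and each new bucket is built from scratch. The total size of all buckets ever built is $O(N\log N)$.

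Each bucket has a static segment tree with at most $d=O(\log N)$ levels. Its leaves are the $x$-coordinates of the endpoints and the open intervals into which they divide the $x$-axis. Each node corresponds to a vertical slab, and a segment *spans* the node if its $x$-range contains that of the slab. As usual, a segment is divided into $O(\log N)$ *fragments*, one at each maximal node that it spans. Let $F_v$ be the set of fragments at $v$ and its descendants. For a bucket of $m$ segments, $\sum_v|F_v|=O(m\log^2N)$.

We partition each $F_v$ into a sequence of *blocks*, which may be empty. The boundary between two consecutive blocks is a *cut*. Each block at a non-root node has a *parent* block at the parent node. The blocks at $v$ with a common parent form a *list*, and all blocks at the root form one list. A cut inside a list is *exposed*. We maintain three invariants.

1. The map from blocks to parents preserves order. A block at $v$ is either a *singleton*, which consists of one fragment at $v$ and has no children, or the union of its children.
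2. A cut at $v$ may have an *owner*, which is a stored segment, from any bucket, that spans $v$. The fragments before the cut lie on or below the owner, and those after it lie on or above. The owners at $v$ occur in bottom-to-top order, with repetitions allowed.
3. Every exposed cut has an owner.

If a block $Y$ precedes a block $X$ at the same node, we can follow parents until their ancestors first lie in a common list. This gives the following observation.

$(\ast)$ For some ancestor $X'$ of $X$, possibly $X$ itself, the cut just before $X'$ is exposed and has the fragments of $Y$ on or below its owner.

**Construction.** We build the lists top-down, as in the trapezoid method of Preparata [13]. Consider a nonempty set of fragments that is to form a list at $v$, starting with all fragments at the root. Let $f_1,\dots,f_r$ be those at $v$ itself, from bottom to top. The list is
$$G_0,\{f_1\},G_1,\dots,\{f_r\},G_r,$$
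where the $G_i$ group the remaining fragments by their position relative to $f_1,\dots,f_r$. The segment of $f_i$ owns the two cuts next to $\{f_i\}$. Each $G_i$ passes its fragments to the children of $v$. Cuts between different lists get no owner. Invariant 2 holds within each list by construction, and across lists by $(\ast)$.

**Convex hulls.** We represent a fragment by its endpoints, moving an excluded endpoint inward by a symbolic infinitesimal. A fragment is strictly above, or strictly below, a line exactly when both of its representatives are.

The two sides of any cut have disjoint convex hulls. For a cut created with an owner, this follows from Invariant 2, because only the owner's own fragment can touch the owner. An initial cut without an owner inherits the property from a cut at the parent node. Afterwards, the two sides of a cut only lose fragments.

We store each list in a balanced tree. As in [12], each tree node holds the convex hull of its blocks, which we keep in a persistent balanced tree. By Lemma 2.3, this hull is obtained from those of the two children in polylogarithmic time. The hull of a non-singleton block is obtained in the same way from its two child lists, which lie in disjoint slabs. Thus, changing a block, splitting a list, or concatenating two adjacent lists takes polylogarithmic time, including the updates to all ancestors.

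**Deletions.** To delete a segment, we remove its fragments, and all the cuts that it owns lose their owner. Then, while some exposed cut has no owner, we remove that cut by merging its two blocks and concatenating their child lists. This may expose further cuts. A nonempty singleton is never merged, since its segment owns both adjacent cuts. This process restores the invariants, and it never removes a cut whose owner is still stored.

**Queries.** Assume that $p$ is left of $q$; the other case is symmetric. Let $B=\lceil cK\log^3N\rceil\ge 8d$, for a large constant $c$. We keep a segment $\sigma=[p,z)$, initially $[p,q)$, which only gets shorter. We search the buckets one after another, starting Algorithm 1 at each root.

> **Algorithm 1.** Searching a list at a node $v$ whose slab meets $\sigma$.
>
> 1. Locate the place where $\sigma$ enters the slab by binary search among the owners of the cuts inside the list. Let $X_v$ be the block at that position. (If $\sigma$ enters on an owner, take a block next to that owner's cut.)
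> 2. Shorten $\sigma$ to end at its first intersection, if any, with the owners of the exposed cuts next to $X_v$, or with $X_v$ itself if it is a singleton.
> 3. Return if $\sigma$ no longer meets the slab, if $X_v$ has no children, or if $\sigma$ spans $v$ and the hull of $X_v$ lies strictly on one side of $\sigma$.
> 4. Otherwise, *open* $v$. If this is the $B$-th node opened in the bucket, shorten $\sigma$ to end at the left boundary of the slab, and *abandon* the bucket.
> 5. Search the left child list of $X_v$ and then the right one. Skip a list if it has no blocks or if $\sigma$ does not meet its slab.

After all the buckets are searched, we return $z$. The answer is soft if the last shortening of $\sigma$ came from abandoning a bucket, and hard otherwise.

For a soft answer, we also modify the bucket that was abandoned last. We go bottom-up through its opened nodes $v$ that the final $\sigma$ spans. At each of them, we split $X_v$ into the fragments below $\sigma$ and those above it, and make $\sigma$ the owner of the new cut.

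### 2.2 Analysis

**Lemma 2.4.** *Queries return valid answers and preserve the invariants. A soft answer creates at least $B/2$ cuts, each dividing a block into two nonempty parts.*

*Proof.* After Step 2, the part of $\sigma$ in the slab lies strictly between the owners of the exposed cuts next to $X_v$. By Invariant 2, it avoids every other block of the list. It also avoids $X_v$ if the search returns in Step 3. When a bucket is abandoned, all fragments not yet ruled out lie to the right of the shortened $\sigma$. Hence the final $\sigma$ meets no stored segment. In a hard answer, $z$ is $q$ or lies on a stored segment, so the answer is valid.

Suppose that a bucket is abandoned at a node $u$ whose slab has left boundary $x^*$. Any node opened earlier is an ancestor of $u$ or lies to its left. So its slab lies within $[x(p),x^*)$, unless it is an ancestor of $u$, contains $x(p)$, or contains $x^*$. This leaves at least $B-1-3d\ge B/2$ opened nodes spanned by the shortened $\sigma$. In particular, $x^*>x(p)$, so soft answers are valid.

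Now let the answer be soft, and let $v$ be one of these nodes. Each fragment of $X_v$ is strictly above or strictly below $\sigma$. Both kinds occur, because $v$ was opened.

In a child list of $X_v$ at a node $w$, the blocks before $X_w$ are below $\sigma$ and those after it are above. The block $X_w$ either lies on one side of $\sigma$ or has just been split. Thus, splitting $X_v$ amounts to dividing each child list into a prefix and a suffix. This preserves Invariants 1 and 3.

By $(\ast)$ and Step 2, all blocks before $X_v$ at $v$ are below $\sigma$. Symmetrically, all later blocks are above it. Finally, the owner of any earlier cut is on or below a fragment of $X_v$ that is below $\sigma$. This owner spans $v$ and is disjoint from $\sigma$, so it is below $\sigma$. Later cuts are symmetric, which proves Invariant 2. ∎

*Proof of Theorem 2.2.* Building the buckets takes $N\log^{O(1)}N$ time and creates $O(N\log^3N)$ cuts. A query searches $O(B\log N)$ lists and creates at most $B$ cuts. Each cut loses its owner at most once and is removed at most once. Each of these steps takes polylogarithmic time, which gives the time bound.

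Fix a moment, and let $S$ be the set of soft segments stored at that moment. Until then, no cut created by a member of $S$ is removed while its bucket exists.

Consider a node $v$ of any bucket, past or present, and partition $F_v$ using only these cuts. Let $\Phi$ be the sum of $\max(|Z|-1,0)$ over the parts $Z$. By Lemma 2.4, each new cut from $S$ decreases $\Phi$ by one. Deleting fragments does not increase $\Phi$. So $S$ creates no more cuts at $v$ than the initial size of $F_v$.

Summing over all nodes of all buckets gives $|S|\cdot B/2=O(N\log^3N)$. For large enough $c$, this implies $|S|\le N/K$. ∎

## 3 Motorcycle Graphs

Motorcycle $i$ moves along the ray $p_i(t)=s_i+tv_i$, $t\ge0$. If the rays of $i$ and $j$ cross, the *arrival time* $a_{ij}$ is the time at which $i$ would reach the crossing.

By *general position* we mean the following conditions, which are also assumed in [14]:

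- The supporting lines are distinct.
- No starting point lies on another ray.
- No three rays share a point.
- For every crossing, $a_{ij}\ne a_{ji}$.

After a shear, no ray is vertical.

We may also assume that all arrival times are distinct. To achieve this, give motorcycle $i$ a head start of $i\eta$, for a symbolic infinitesimal $\eta$. This changes no crash location. All times and coordinates that we compute have the form $\alpha+\beta\eta$, so the overhead is constant. (The infinitesimal of Section 2 is taken to be much smaller than $\eta$.)

Let $c_i\le\infty$ be the true crash time of $i$. Then $c_j$ is the least $a_{ji}$ for which $a_{ij}<a_{ji}$ and $a_{ij}\le c_i$. In this situation we even have $a_{ij}<c_i$, since the first motorcycle to reach a crossing does not crash there. For every crossing,
$$c_i\le a_{ij}\quad\text{or}\quad c_j\le a_{ji}.\tag{1}$$

Let $T$ be a time later than all arrival times. We can find one in $O(n\log n)$ time, because the leftmost and rightmost crossings of the supporting lines involve lines that are adjacent in the vertical order at $x=-\infty$ or $x=+\infty$.

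### 3.1 Narrowing a time window

We need a binary search in the spirit of parametric search [11], in which the simulation supplies the outcomes of the comparisons. Its proof combines hereditary segment trees [3] with weighted medians [8].

**Lemma 3.1.** *Given a set $A$ of $m\le n$ motorcycles and an open time interval $W$, there is a procedure with the following behavior. It repeatedly proposes a time $h\in W$, after which $W$ is replaced by an arbitrary open subinterval not containing $h$. It stops after $O(\log^2n)$ proposals and $(m+1)\log^{O(1)}n$ time. At that point, no pair $i,j\in A$ has both $a_{ij}$ and $a_{ji}$ in $W$.*

*Proof.* We partition $A$ into groups so that the segments $p_i(W)$ within a group are pairwise disjoint. Shrinking $W$ preserves this property. We start with groups of size one and merge the groups in pairs, in $O(\log n)$ stages.

In a stage, we build a segment tree for each pair of groups. At each node we sort the fragments of each group vertically. Consider a segment $s$, and one of the $O(\log n)$ nodes $u$ whose subtree contains a fragment of $s$. The fragments of the other group at $u$ that cross $s$ form a contiguous range, and $s$ meets them in order. We find this range by binary search. It gives an implicit sorted sequence of arrival times of the motorcycle of $s$.

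There are $O(m\log n)$ sequences in total. Two crossing fragments lie at nodes on a common root-to-leaf path. Hence every crossing between paired groups contributes at least one of its two arrival times to some sequence.

While some entry lies in $W$, we restrict each sequence to $W$ and take its median. We propose the median $h$ of these medians, weighted by the lengths of the restricted sequences. At least a quarter of the remaining entries are at most $h$, and at least a quarter are at least $h$. After $O(\log n)$ proposals no entry remains, and the paired groups can be merged. Each proposal takes $m\log^{O(1)}n$ time. ∎

### 3.2 Algorithm description

The algorithm has a *clock* $\tau$, which starts at $0$ and never decreases. A motorcycle is *live* until it is marked as crashed. Motorcycle $i$ has a *tip* $t_i$, initially $0$, and a *track* $p_i([0,t_i))$.

Each track is a concatenation of half-open *pieces*. All pieces are stored in a soft ray-shooting structure, so the tracks are pairwise disjoint. To *cut back* a track is to lower its tip. This deletes pieces and may shorten one. A shortened piece is deleted and reinserted, so it no longer counts as soft.

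The work is organized in nested *rounds*. A piece belongs to the round that created it, even after being shortened. A motorcycle may also have *barriers*, each belonging to some round. A barrier is a time beyond which the track may not be extended until the clock reaches that time.

**Extending a track.** The operation $\mathrm{Extend}(j,h)$ applies to a live motorcycle with $t_j<h$. Let $g$ be the minimum of $h$ and the barriers of $j$ later than $\tau$. If $t_j<g$, we query $[p_j(t_j),p_j(g))$, append the resulting piece, and update $t_j$. We call the value of $t_j$ after the operation its *stop time*. There are five outcomes.

- *Complete:* $t_j=h$.
- *Held:* $t_j=g<h$.
- *Soft:* the answer is soft.
- *Blocked:* the query hits the track of a motorcycle $i$ with $a_{ij}\le\tau$.
- *Break:* the query hits a piece $P$ of a motorcycle $i$ with $a_{ij}>\tau$.

In the last case we say that $j$ *breaks* $P$, and we call $i$ the *victim*. We cut $i$ back to the later of $\tau$ and the start time of $P$. We also give $j$ a barrier at $a_{ji}$, which belongs to the round of $P$.

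**The recursion.** The procedure $\mathrm{Advance}(\ell,H)$ moves the clock to the *horizon* $H$, and $\ell$ is its *level*. Let $\Delta\ge2$ be an integer to be chosen later, and let $L=\lceil\log_\Delta n\rceil$. The whole algorithm is the call $\mathrm{Advance}(L,T)$. A call at level $0$ counts as a single round.

> **Algorithm 2.** $\mathrm{Advance}(0,H)$.
>
> While some live motorcycle has its tip before $H$:
>
> 1. Let $j$ be a live motorcycle with the smallest tip, and set $\tau\leftarrow t_j$.
> 2. Call $\mathrm{Extend}(j,H)$. If this is a break with stop time $\tau$, call it once more.
> 3. If $j$ was blocked with stop time $\tau$, mark it as crashed.
>
> Finally, set $\tau\leftarrow H$.

At level $\ell\ge1$ we write $k=\Delta^{\ell-1}$.

> **Algorithm 3.** $\mathrm{Round}(\ell,h)$.
>
> 1. List the live motorcycles with tips before $h$. Call $\mathrm{Extend}(j,h)$ once for each of them.
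> 2. If at least $9k$ of the stop times are before $h$, *lower* $h$ to the $9k$-th smallest one, and remove the parts of this round's pieces from time $h$ on.
> 3. Call $\mathrm{Advance}(\ell-1,h)$.
>
> *Abort* as soon as $3k$ breaks have occurred in Step 1, or as soon as $14k$ breaks of pieces of this round or enclosing rounds have occurred during Step 3.

An abort also ends all calls nested in the round, innermost first. If one break triggers several aborts, the outermost one applies.

Whenever a round ends, for any reason, we discard its barriers and remove the parts of its pieces from time $\tau$ on. Thus, pieces that extend beyond $\tau$ belong to rounds in progress, and they appear along each track from the outermost round to the innermost.

> **Algorithm 4.** $\mathrm{Advance}(\ell,H)$ for $\ell\ge1$.
>
> While $\tau<H$, run an *epoch*. An epoch sets $D\leftarrow H$ and then makes up to two *passes*, each as follows:
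>
> 1. Let $A$ be the set of live motorcycles with tips before $D$.
> 2. Run Lemma 3.1 on $A$ with the window $W=(\tau,D)$, and *try* each proposed time.
> 3. *Try* $D$. We call this the *final round* of the pass.
>
> To *try* $h$, run $\mathrm{Round}(\ell,h)$. If it aborts, set $D$ to its last value of $h$. If it finishes and either it lowered $h$ or $\tau=D$, end the epoch at once.

An abort happens at a break, when $\tau<h$, so the window stays nonempty. If the epoch continues after trying $h$, then $\tau=h$ or $D\le h$, as Lemma 3.1 requires.

We keep the live tips, and the barriers of each motorcycle, in balanced search trees.

### 3.3 Analysis

**Lemma 3.2.** *The following hold throughout the algorithm.*

1. *If $i$ is marked as crashed, then $t_i=c_i\le\tau$. If $i$ is live, then $t_i\ge\tau$ and $c_i\ge\tau$.*
2. *If $j$ is blocked with stop time $t$, then $c_j\le t$.*
3. *If $j$ is live and $c_j=\tau$, then $t_j=\tau$, and any extension of $j$ is blocked with stop time $\tau$.*

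*Proof.* We first derive (2) and (3) from (1). If $j$ is blocked by $i$, then $a_{ij}\le\tau$ and $a_{ij}<t_i$, so $a_{ij}\le c_i$. Also $a_{ij}<a_{ji}=t$. This gives (2).

If $j$ crashes into $i$ at time $\tau$, then $a_{ij}<\min(\tau,c_i)\le t_i$. So the crash point is on the track of $i$, which gives (3).

Statement (1) holds initially. No track is cut back to before $\tau$, and marking a crash is correct by (2). It remains to consider a move of the clock to a time $t$, which is at most every live tip. Suppose that a live $j$ crashes into some $i$ at time $c_j<t$. Then $a_{ij}<\min(t,c_i)\le t_i$ and $a_{ji}<t_j$. The two tracks would intersect, a contradiction. ∎

When the clock reaches $T$, the live motorcycles are therefore exactly those that never crash, so the output is correct. We now bound the running time.

**Lemma 3.3.** *When Step 3 of a round begins, at most $12k$ live motorcycles have tips before $h$. At most $26k$ ever do during that step. Hence a call at level $\ell$ with horizon $H$ involves at most $26\Delta^\ell$ live motorcycles with tips before $H$.*

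*Proof.* Fewer than $9k$ motorcycles stopped before the last value of $h$, and fewer than $3k$ were victims in Step 1. Any other live motorcycle gets a tip before $h$ only through a break of a piece of this round or an enclosing one. Step 3 has at most $14k$ such breaks. For the outermost call, $n\le\Delta^L$. ∎

The next lemma is the reason for the barriers. Without them, a single motorcycle that is about to crash could break many pieces.

**Lemma 3.4.** *Suppose that a round of level at least $1$ starts at clock value $\tau_0$, and that $b$ of its own pieces are broken during one of its steps. Then at least $b/2$ motorcycles have crash times in $[\tau_0,h)$, where $h$ is the horizon during that step.*

*Proof.* In each such break, both motorcycles are live and both arrival times are before $h$. By Equation (1), we can charge the break to one of the two whose crash time is at most its arrival time. That crash time lies in $[\tau_0,h)$.

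A motorcycle has at most one piece in the round, and nothing of a broken piece remains beyond the clock. So each motorcycle is charged at most once as a victim. We show that it is also charged at most once as a breaker. In Step 1 this is clear, since it is extended only once.

Suppose that, during Step 3, $j$ is charged for breaking $P_1$ and later for breaking $P_2$, with arrival times $a_1$ and $a_2$. The pieces of the round only shrink during Step 3, so $P_2$ was present at the first break. It was then disjoint from the track $p_j([0,a_1))$ and from $P_1$. Therefore $a_2>a_1$.

The barrier at $a_1$ belongs to this round, so the second break requires $\tau\ge a_1\ge c_j$. By Lemma 3.2, $j$ is then blocked immediately, a contradiction. ∎

Call a soft piece *permanent* if it is still intact when the clock reaches its end. A permanent piece is never deleted. A *unit of progress* of an epoch at level $\ell$ is any of the following:

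- **(a)** a crash time in the closed interval swept by the clock during the epoch;
- **(b)** a permanent piece created by one of the epoch's level-$\ell$ rounds;
- **(c)** a break, during the epoch, of a piece of a round of level above $\ell$;
- **(d)** a barrier of a round of level above $\ell$ that the clock first reaches during the epoch.

**Lemma 3.5.** *Every epoch that is not the last one in its call advances the clock and has at least $k/2$ units of progress.*

*Proof.* The final round of a pass either aborts or ends the epoch. So there are three ways for the epoch to end. We first assume that there are at most $k-1$ units of type (c).

*Case 1: a round lowers its horizon and finishes.* The clock reaches $9k$ of its stop times. Fewer than $3k$ of these come from breaks.

If at least $k$ of the round's pieces are broken in Step 3, Lemma 3.4 gives $k/2$ units of type (a). Otherwise, fewer than $3k+k+k$ breaks affect the round's pieces: those in Step 1, those of its own pieces in Step 3, and those of type (c). Each affects at most one piece of the round.

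Hence at least $k$ of the $9k$ extensions were blocked, were soft with a piece that stayed intact, or were held. These give distinct units of types (a), (b), and (d), respectively. For type (d), note that a motorcycle is extended only once in Step 1, so a barrier that holds it there belongs to an enclosing round.

*Case 2: the clock reaches $D$.* Since the epoch is not the last, $D<H$. So $D$ is the last horizon of a round of this epoch that aborted. At least $2k$ of that round's own pieces were broken in the step in which it aborted. Lemma 3.4 gives $k$ units of type (a).

*Case 3: the final rounds $R_1$ and $R_2$ of both passes abort.* We show that this is impossible under our assumption.

A *newcomer* of a pass is a live motorcycle outside $A$ whose tip drops below $D$ during the pass. It must be the victim of a break of type (c), so each pass has at most $k-1$ newcomers.

Call a break *internal* to a final round if the piece belongs to that round and both motorcycles are in $A$. By Lemma 3.1, one of the two arrival times must then equal the clock value at the start of the round. It can only be the breaker's. Arrival times are distinct, so a final round has at most one internal break.

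In Step 1, each newcomer breaks at most one piece and has at most one piece of the round broken. Step 1 of a final round thus has at most $(k-1)+2(k-1)+1<3k$ breaks. So both $R_1$ and $R_2$ abort in Step 3.

Let $h_1$ be the last horizon of $R_1$. Let $C$ be the set of live motorcycles with tips before $h_1$ when Step 3 of $R_1$ begins. By Lemma 3.3, $|C|\le12k$. At that moment, all other live motorcycles have disjoint tracks reaching $h_1$. Therefore, *no two of them cross with both arrival times before $h_1$*.

After $R_1$ aborts, the live members of $C$ again have tips before $h_1=D$. So they belong to the set $A$ of the second pass.

Now consider a break of a piece of $R_2$. Both arrival times are before $h_1$, so the victim or the breaker is in $C$. At most $12k$ such breaks have their victim in $C$. In every other one the breaker is in $A$, so either the victim is a newcomer or the break is internal. Including type (c), the number of breaks that count toward aborting $R_2$ in Step 3 is at most
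$$12k+(k-1)+1+(k-1)<14k.$$
This is a contradiction.

If instead there are at least $k$ units of type (c), these units already give the required progress. For such an epoch we count only them, and we neither need nor claim that the clock advances.

In Cases 1 and 2, the epoch ends with a finished round whose horizon exceeds its starting clock value. This remains true after lowering, because at most one motorcycle is at a crossing at time $\tau$, so at most one stop time equals $\tau$. ∎

Thus the clause about the clock in Lemma 3.5 applies to the epochs with fewer than $k$ units of type (c). These are the only epochs for which we count units of type (a).

**Lemma 3.6.** *The number of iterations in a call at level $0$ is $O(1)$, plus the number of permanent pieces it creates, plus the number of barriers of higher levels that the clock reaches during the call.*

*Proof.* The call involves at most $26$ motorcycles and breaks at most $14$ pieces of higher levels.

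Consider breaks of its own pieces, with breaker $j$ and victim $i$. A break with $a_{ji}>\tau$ happens at most once per ordered pair, because of the barrier. After a break with $a_{ji}=\tau$, the second extension moves $t_j$ beyond $\tau$. This break can recur only if $j$ becomes a victim at the same clock value. That requires a break of one of the two previous kinds, since only $j$ is at a crossing at time $\tau$. So there are $O(1)$ breaks, and $O(1)$ barriers of level $0$.

Now take two consecutive selections of the same motorcycle, with no break involving it from the first selection until the second. If it was held the first time, the clock has now reached its barrier. If its answer was soft, the piece is now permanent. If it was blocked, it is now marked as crashed, by Lemma 3.2. If the extension was complete, there is no second selection. ∎

*Proof of Theorem 1.1.* We use Theorem 2.2 with $K=N/n$, where $N$ is chosen below. Consider any initial part of the execution with at most $N$ data structure operations. It creates at most $N/K=n$ permanent pieces. We treat an epoch in progress as the last one in its call.

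Let $\rho_\ell$ be the number of rounds at level $\ell\ge1$, and define
$$w_\ell=\Delta^{\ell-1}\rho_\ell,\qquad U_\ell=n+\sum_{m>\ell}w_m .$$
At most $17\Delta^{m-1}$ pieces of a level-$m$ round are broken. So the levels above $\ell$ account for at most $17U_\ell$ breaks, and at most as many barriers.

The epochs at level $\ell$ for which we count crashes sweep intervals of positive length with disjoint interiors. Each crash is therefore counted at most twice. The total progress counted at level $\ell$ is $O(U_\ell)$.

The number of calls at level $\ell$ is at most $\rho_{\ell+1}$, or one if $\ell=L$. In both cases it is at most $U_\ell/\Delta^{\ell-1}$. By Lemma 3.5, there are $O(U_\ell/\Delta^{\ell-1})$ epochs at level $\ell$. By Lemma 3.1, each has $O(\log^2n)$ rounds. Thus, for an absolute constant $c$,
$$U_{\ell-1}=U_\ell+w_\ell\le (c\log^2n)\,U_\ell,\qquad\text{and so}\qquad U_0\le n(c\log^2n)^L .$$

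By Lemma 3.3, the rounds at level $\ell\ge1$ make $O(\Delta w_\ell)$ extensions. By Lemma 3.6, level $0$ makes $O(U_0)$. Each piece is shortened or deleted at most twice. So there are $O(\Delta U_0)$ data structure operations. All other work, including Lemma 3.1, takes $\Delta U_0\log^{O(1)}N$ time.

Set $N=c'\Delta n(c\log^2n)^L$ for a large constant $c'$. Then any initial part of the execution with at most $N$ operations has fewer than $N/2$ of them. Hence the algorithm terminates before reaching $N$ operations. Its running time is
$$NK\log^{O(1)}N=n\,\Delta^2(c\log^2n)^{2L}\log^{O(1)}N .$$
Choosing $\Delta=2^{\lceil\sqrt{\log n\log\log n}\rceil}$ gives $L=O(\sqrt{\log n/\log\log n})$ and the claimed bound. ∎

### 3.4 Special cases and remarks

**Straight skeletons.** The motorcycle graph *induced* by a polygon has a motorcycle at each reflex vertex, moving with the velocity that the vertex has when the polygon shrinks. Motorcycles also crash at the boundary. Cheng, Mencel, and Vigneron [4, Theorem 1] compute the straight skeleton from this graph in $O(n\log n\log r)$ time, for a polygon with $n$ vertices, $r$ of them reflex, and possibly with holes.

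We say that the polygon is in general position if its motorcycles are, no ray passes through another vertex, and no two rays cross on an edge.

**Corollary 3.7.** *The straight skeleton of an $n$-vertex polygon with holes in general position can be computed in $n\cdot2^{O(\sqrt{\log n\log\log n})}$ time.*

*Proof.* We insert the open edges into the data structure at the start, and treat an extension that hits an edge as blocked. We include the times at which rays meet edges among the arrival times. Lemma 3.2 still holds, with an edge playing the role of a track laid before time $0$. Edges are never broken, so the rest of the analysis is unchanged. We then apply [4]. ∎

**Bounded precision.** For inputs of bounded precision, Vigneron and Yan [14] replace halving queries by midpoints. Combining their rule with soft ray shooting removes the need for the recursion.

**Theorem 3.8.** *Suppose that the starting points and velocities of $n$ motorcycles in general position have $w$-bit rational coordinates. Then the motorcycle graph can be computed in $nw\log^{O(1)}(nw)$ time on a real RAM.*

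*Proof.* Arrival times are $O(w)$-bit rationals. So we may take $T=2^{O(w)}$, and two arrival times of the same motorcycle differ by at least $\delta=2^{-O(w)}$.

We run $\mathrm{Advance}(0,T)$ with a different rule for breaks. Each of the two motorcycles, with arrival time $a$ at the crossing, gets barriers at $a$ and $(\tau+a)/2$, and is cut back to $(\tau+a)/2$. Lemma 3.2 still applies.

Charge each break to a motorcycle $i$ with $c_i\le a$, using Equation (1). By Lemma 3.2, $c_i\in(\tau,a]$. This interval contains no barrier that $i$ had before the break.

Let $(\tau',a']$ be the interval of the next break charged to $i$. It contains $c_i$, but neither $a$ nor $(\tau+a)/2$. So it lies in one half of $(\tau,a)$. Moreover, $\tau<a'<a$ implies $a-\tau\ge\delta$. Hence $i$ is charged $O(\log(T/\delta))=O(w)$ times.

There are therefore $O(nw)$ breaks and barriers. By the last paragraph of the proof of Lemma 3.6, there are $O(nw+N/K)$ iterations, and the same bound holds for data structure operations. We apply Theorem 2.2 with a large constant $K$ and a sufficiently large $N=\Theta(nw)$. ∎

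## 4 Conclusions

Motorcycle graphs do not require general ray shooting or range searching. Rays that survive pay for the work of shooting them, and rays that are withdrawn can be charged to crashes. The resulting exponent is optimal, since the output has linear size.

We leave three questions open.

- Is $n\log^{O(1)}n$ time possible for arbitrary real inputs? Our recursion loses a polylogarithmic factor at each level.
- Do the same bounds hold on a word RAM? Our bounds count arithmetic operations. A soft stop time may be derived from earlier stop times, and we do not bound the bit length of these numbers.
- Can degenerate straight skeletons be computed in almost-linear time? There, simultaneous collisions create new motorcycles, which our analysis does not cover.
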